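\documentclass{amsart}
\usepackage{amssymb}
\usepackage{booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\heading}[1]{\vspace{1cm}\centerline{\bf #1}\addcontentsline{toc}{part}{\bf #1}\vspace{7mm}}
\newcommand{\assumption}[2]{\par\medskip\noindent\fbox{\begin{minipage}{0.97\textwidth}{\bf Assumption $A_{#1}$.} #2\end{minipage}}\par\medskip}

\title{Sinai billiards and rough curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study planar dispersing billiards with finite horizon whose curvature is regular only on average. Suppose that the curvature is bounded away from zero, has one-sided limits, and belongs to a Besov space of some positive order. Then the collision map is Bernoulli and mixes exponentially fast, and the Lorentz gas converges to a nondegenerate Brownian motion.

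This covers curvatures of bounded variation, which may jump on a dense set, and continuous curvatures in a fractional Sobolev space, whatever their modulus of continuity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\heading{I. INTRODUCTION.}

A particle that bounces between convex obstacles is chaotic for a simple reason: each collision spreads a beam of nearby trajectories. For this one only needs a positive lower bound on the curvature $K$ of the obstacles. The statistical theory asks for much more. The derivative of the collision map is as irregular as $K$, and the theory rests on uniform bounds for its distortion along arbitrarily long orbits. So it is developed for boundaries of class $C^3$. \\

\noindent \textit{We prove \textbf{ergodicity and exponential mixing} for Sinai billiards with $C^{1,1}$ scatterers whose curvature has one-sided limits and \textbf{any positive amount of Besov regularity} in $L^1$. The collision map may fail to be $C^1$ on every open set. We use \textbf{no bounded distortion estimate}. Instead we exchange the futures of nearby orbits, and then solve a renewal equation for the transfer operator.}

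\section{Dispersing billiards and their statistics}

Sinai \cite{sinai} proved that smooth dispersing billiards are ergodic and have the $K$-property, and Gallavotti and Ornstein \cite{go} showed that they are Bernoulli. Bunimovich and Sinai \cite{bs} obtained the Brownian limit of the periodic Lorentz gas with finite horizon. See also Bunimovich, Sinai and Chernov \cite{bsc}. \\

Exponential decay of correlations is due to Young \cite{young}, and Chernov \cite{chernov} extended it to other classes of tables. There are now proofs by coupling, presented in the book of Chernov and Markarian \cite{cm}, and by the spectral analysis of the transfer operator, due to Demers and Zhang \cite{dz}. Demers and Liverani \cite{dl} survey the recent developments. Tables with finitely many corners were treated by De Simoi and T\'oth \cite{dst} and by Brown and N\'andori \cite{bn}. In all these works the boundary consists of finitely many arcs of class $C^3$ or better.

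\section{How smooth must a scatterer be?}

The classical distortion estimates add up the oscillations of $K$ over arcs of exponentially decreasing length. One expects them to tolerate a H\"older or Dini modulus of continuity (see Boukhecham \cite{bou} for hyperbolic attractors), and finitely many jumps can be added to the singular set. They give nothing when the jumps are dense, or when $K$ is merely absolutely continuous. \\

This is a real difficulty, since hyperbolic systems with a continuous derivative can behave badly. Bowen \cite{bowen} found a $C^1$ horseshoe of positive measure, Robinson and Young \cite{ry} a $C^1$ Anosov diffeomorphism whose foliations are not absolutely continuous, and Quas \cite{quas} a $C^1$ expanding map that preserves Lebesgue measure and is not ergodic. \\

For expanding maps of the interval it is well understood that integral conditions on the derivative can replace pointwise ones. The method of Lasota and Yorke \cite{ly} was extended to derivatives of bounded variation by Hofbauer and Keller \cite{hk}, and to derivatives of bounded $p$-variation by Keller \cite{keller}. It is natural to ask if Sinai billiards keep their properties under conditions of this kind. We show that they do. As far as we know, even ergodicity is new for these tables.

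\section{What replaces bounded distortion?}

We play a {\bf subexponential loss} against an {\bf exponential gain}. Since $K$ has one-sided limits, the distortion over $n$ collisions is at most $Ce^{\epsilon n}$ once finitely many cuts are made. Since $K$ is in a Besov space, it is almost constant at an exponentially small scale outside a set of exponentially small measure. It follows that the itinerary of an orbit is, on average, exponentially close to a Markov chain with long memory. Next we show that {\bf eigenfunctions have bounded variation}, and the expansion of curves forces them to be constant. Finally a {\bf renewal equation} with coefficients of finite rank turns weak mixing into exponential mixing. \\

Several tools are borrowed. The homogeneity strips come from \cite{bsc}, the one-step expansion estimate from \cite{chernov,cm}, and the counting of curves by their last long ancestor from \cite{dz}. The quadratic form in Lemma \ref{close} is a finite-difference version of the usual one, see Liverani and Wojtkowski \cite{lw}. Our proof of ergodicity starts from Hopf's argument and from the tail bound of Sinai and Chernov \cite{sc}. Approximating a transfer operator by averages on cylinders is classical \cite{pp}, and operator renewal equations were brought to the decay of correlations by Sarig \cite{sarig}. We prove the geometric estimates we need, because the published versions assume more smoothness. \\

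We do not know if the Besov condition can be dropped. In particular we do not decide whether {\it every} dispersing table of class $C^2$ is ergodic.

\heading{II. PRELIMINARIES.}

\section{Tables}

A {\bf table} is a $\mathbb Z^2$-periodic family of pairwise disjoint compact convex subsets of $\mathbb R^2$, the {\bf scatterers}, which is finite modulo $\mathbb Z^2$. Let $\Gamma$ be the union of their boundaries modulo $\mathbb Z^2$, with arc length $r$. Let $\tau_{\min}>0$ be the least distance between two scatterers.

\assumption{1}{The boundaries are $C^{1,1}$ curves whose curvature satisfies $0<K_{\min}\leq K\leq K_{\max}$. The lengths of the free flights are bounded.}

The phase space is $M=\Gamma\times[-\pi/2,\pi/2]$. Here $\varphi\in[-\pi/2,\pi/2]$ is the angle between the outgoing velocity and the normal, oriented so that the velocity turns at the rate $K\,dr+d\varphi$. Points with $|\varphi|=\pi/2$ are {\bf tangential}. The collision map $T\colon M\to M$ preserves the probability $\mu$ proportional to $\cos\varphi\,dr\,d\varphi$. The time reversal $(r,\varphi)\mapsto(r,-\varphi)$ conjugates $T$ to $T^{-1}$. We write
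$$z_k=T^kz=(r_k,\varphi_k),\quad c_k=\cos\varphi_k,\quad K_k=K(r_k),\quad \kappa_k=2K_k/c_k,$$
and $\tau_k$ is the length of the flight from $z_k$ to $z_{k+1}$.

\section{Rough curvature}

\assumption{2}{The function $K$ has one-sided limits at every point.}

\assumption{3}{There is $s\in(0,1]$ such that
$$\int_\Gamma|K(r+h)-K(r)|\,dr\leq Ch^s \quad\text{for } 0<h<1.$$}

For $s<1$, Assumption $A_3$ says that $K$ belongs to the Besov space $B^s_{1,\infty}$. Both assumptions hold in each of the following cases.
\begin{itemize}
\item[i.] $K$ has bounded $p$-variation for some $p<\infty$. Here $s=1/p$.
\item[ii.] $K$ is continuous and belongs to $W^{s,p}$ for some $s>0$ and $p\geq1$.
\end{itemize}
Examples are easy to build. Every $\pi$-periodic measurable function of the normal direction, bounded away from $0$ and $\infty$, is the radius of curvature of a closed convex curve. It can have bounded variation and jump on a dense set. It can also be absolutely continuous and violate any given modulus of continuity.

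\section{Words}\label{words}

Let $k_0$ be a large integer, to be fixed in Lemma \ref{onestep}. The {\bf strips} are
$$H_0=\{|\varphi|<\pi/2-k_0^{-2}\},\qquad H_{\pm k}=\{(k+1)^{-2}<\pi/2\mp\varphi<k^{-2}\},\quad k\geq k_0.$$
Let $S$ be the complement of their union. The {\bf letter} $\omega(z)$ records the strips of $z$ and $Tz$, and the ordered pair of scatterers, modulo $\mathbb Z^2$, joined by the flight. Then $\omega_k=\omega\circ T^k$ is a stationary process with a countable alphabet. The {\bf word} of an orbit segment $z_i,\dots,z_j$ is $\omega_i\cdots\omega_{j-1}$.

Let $\F[i,j)$ be the $\sigma$-algebra generated by $\omega_k$, $i\leq k<j$, and let $\mu(w)$ be the probability of the word $w$. Given a past $x=(\omega_k)_{k<0}$, denote by $P_x$ the conditional law of the future $(\omega_k)_{k\geq0}$. Denote by $P_x^m$ its conditional law given only the last $m$ letters of $x$. We use $\|\cdot\|$ for the total variation norm. The coefficients of absolute regularity are
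$$\beta(n)=\int\sup_{F\in\F[n,\infty)}|P_x(F)-\mu(F)|\,d\mu.$$

\heading{III. STATEMENT OF RESULTS.}

\section{Exponential mixing and its consequences}

\begin{theorem}[Main Theorem]\label{main} Suppose $A_1$--$A_3$. Then the letters generate the Borel $\sigma$-algebra modulo null sets, and there are $C>0$ and $\theta<1$ such that
$$\beta(n)\leq C\theta^n \quad\text{for every } n\geq0.$$
\end{theorem}

\begin{corollary}[Ergodicity and decay of correlations]\label{decay} Suppose $A_1$--$A_3$. Then $(T,\mu)$ is Bernoulli. For every $\alpha\in(0,1]$ there are $C>0$ and $\theta<1$ such that
$$\Big|\int f\cdot g\circ T^n\,d\mu-\int f\,d\mu\int g\,d\mu\Big|\leq C\theta^n|f|_{C^\alpha}|g|_{C^\alpha}$$
for all $f,g\in C^\alpha(M)$. Real H\"older observables satisfy the Central Limit Theorem, possibly with zero variance.
\end{corollary}

\begin{corollary}[Diffusion]\label{diffusion} Suppose $A_1$--$A_3$. Let $q(t)\in\mathbb R^2$ be the position at time $t$ of a particle that starts in the unit cell with law $\mu$. As $n\to\infty$, the process $n^{-1/2}q(nt)$, $t\in[0,1]$, converges in law to a Brownian motion with positive definite covariance.
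\end{corollary}

\section{Three properties and a criterion}

The Main Theorem follows from the next four results. Assumption $A_3$ is used directly only in the first one.

\begin{theorem}[Loss of memory on average]\label{memory} Suppose $A_1$--$A_3$. There is $\theta<1$ such that
\begin{equation}\label{M}
\int\|P_x-P_x^n\|\,d\mu\leq C\theta^n.
\end{equation}
The same holds for the reversed process.
\end{theorem}

\begin{theorem}[Upper bound]\label{upper} Suppose $A_1$ and $A_2$. There are $\theta<1$, numbers $\psi_n=e^{o(n)}$ and measurable sets $G_n$ such that
\begin{equation}\label{U}
\mu(G_n^c)\leq C\theta^n\quad\text{and}\quad\mu(A\cap G_n\cap B)\leq\psi_n\,\mu(A)\mu(B)
\end{equation}
for all $A\in\F[-n,0)$ and $B\in\F[n,3n)$. Moreover
\begin{equation}\label{S}
\sum_{|w|=n}\mu(w)^{3/4}\leq C^n.
\end{equation}
\end{theorem}

\begin{theorem}[Eigenfunctions]\label{eigen} Suppose $A_1$--$A_3$. Let $u$ be bounded and measurable, with $u\circ T=\zeta u$ almost everywhere. Assume that $|\zeta|=1$ and that $\zeta(z)$ depends only on the pair of scatterers in $\omega(z)$. Then $u$ is almost everywhere constant on each connected component of $M$. Furthermore $(T,\mu)$ is weakly mixing.
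\end{theorem}

\begin{theorem}[Criterion]\label{criterion} If a weakly mixing stationary process with a countable alphabet satisfies (\ref{M}), (\ref{U}) and (\ref{S}), then $\beta(n)$ decays exponentially.
\end{theorem}

\heading{IV. GEOMETRY OF ROUGH TABLES.}

\section{Notation}

In this part we assume $A_1$ and $A_2$. By $A_2$, for every $\epsilon>0$ there is a finite set $X_\epsilon\subset\Gamma$ such that $\log K$ oscillates by at most $\epsilon$ on each component of $\Gamma\setminus X_\epsilon$. Let
$$S_\epsilon=S\cup\{r\in X_\epsilon\}.$$
Two orbit segments have the same {\bf $\epsilon$-word} if they have the same word and their corresponding points lie in the same components of $M\setminus S_\epsilon$.

Constants $C_\epsilon$ may depend on $\epsilon$. Constants $C$, rates $\theta,\lambda\in(0,1)$ and the constants implied in $\asymp$ do not.

\begin{table}[h]
\centering
\caption{Main symbols}
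\begin{tabular}{cl}
\toprule
Symbol & Meaning\\
\midrule
$\Lambda$ & minimal expansion $1+2K_{\min}\tau_{\min}$\\
$\rho_{i,j}$ & density of $\mu$ in the coordinates $(r_i,r_j)$\\
$p(V)$ & weight of a piece $V$\\
$\Omega_\delta$ & points whose orbits approach the singularities slowly\\
$[z,z']$ & orbit that follows $z$ in the past and $z'$ in the future\\
\bottomrule
\end{tabular}
\end{table}

\section{Unstable curves}

The map $T$ is locally bi-Lipschitz on the open set where neither $z$ nor $Tz$ is tangential. An {\bf unstable curve} is a Lipschitz arc along which $r$ and $\varphi$ are both nondecreasing. For its tangent vectors put $\xi=\cos\varphi\,dr$ and $\eta=K\,dr+d\varphi$. We measure length by $|W|=\int_W\eta$, which is comparable to Euclidean length. The laws of flight and reflection give, up to a common sign,
\begin{equation}\label{jacobi}
\xi_1=\xi+\tau_0\eta,\qquad\eta_1=\eta+\kappa_1\xi_1.
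\end{equation}
The first identity needs only a $C^1$ boundary. It shows that $r_1$ is strictly monotone on every arc where $T$ is continuous. So the image meets the discontinuities of $K$ in a countable set, and the second identity holds almost everywhere.

By (\ref{jacobi}) the image of such an arc is an unstable curve, and in fact a graph with
\begin{equation}\label{slope}
K\leq d\varphi/dr\leq K+1/\tau_{\min}.
\end{equation}
Its length is at most twice the variation of $\varphi$ on it, hence at most $2\pi$. Since $\int\xi_1\leq C|W|$, its length is also at most $C|W|^{1/2}$. The expansion $J_n=\eta_n/\eta$ satisfies
\begin{equation}\label{expansion}
J_1\geq1+\kappa_1\tau_0\geq\max\{\Lambda,\ (\Lambda-1)/c_1\}.
\end{equation}

The {\bf pieces of generation $n$} of $W$ are the curves $V=T^nW'$, where $W'$ is a component of $\{z\in W\colon z_1,\dots,z_n\notin S_\epsilon\}$. The {\bf weight} of $V$ is $p(V)=\operatorname{ess\,sup}_{W'}1/J_n$. Each piece has one ancestor in each earlier generation, and weights are submultiplicative. Using $S$ in place of $S_\epsilon$ we get the {\bf coarse pieces}.

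\begin{lemma}[One step]\label{onestep} If $k_0$ is large, there are $\delta_1>0$ and $\theta_1<1$ with the following property. If $W$ is an unstable curve with $|W|\leq\delta_1$, then its coarse pieces of generation $1$ have total weight at most $\theta_1$. Moreover only finitely many points of $W$ have a tangential image.
\end{lemma}

\begin{proof} Parametrize $W$ by $t$ and let $\ell_t$ be the corresponding ray. The point of $\ell_t$ at distance $d>0$ from its origin moves sideways with speed $\xi+d\eta>0$. Let $W$ be short and $t_1<t<t_2$. Then $\ell_t$ passes strictly between any point of $\ell_{t_1}$ and any point of $\ell_{t_2}$ that are at distance at least $\tau_{\min}$ from the origins. By convexity, the $t$ for which $\ell_t$ meets a given scatterer form an interval, and tangencies occur only at its ends. Boundedly many scatterers are within reach. So at most $N$ points of $W$ have a tangential image, with $N$ independent of $k_0$. On each remaining arc $\varphi_1$ is monotone. Hence each strip contains at most $N+1$ coarse pieces.

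We claim that $H_0$ contains at most one, if $\delta_1$ is small in terms of $k_0$. Suppose that $t_1<t_2$ are mapped into $H_0$, on the scatterers $O$ and $O'$. These collisions are uniformly transversal, so every ray of $W$ crosses $O$ and $O'$ near the two collision points. Each collision is the first on its own ray. Thus the two points are close, and $O=O'$. Suppose that a ray $\ell_t$, $t_1<t<t_2$, meets another scatterer at a point $y$ before $O$. That scatterer contains a disc of radius $\min\{1/K_{\max},\tau_{\min}/10\}$ containing $y$. The flights of $t_1$ and $t_2$ pass on the two sides of $y$, at distance at most $C\delta_1$. So one of them meets the disc, which is impossible. This proves the claim.

By (\ref{expansion}) the total weight is at most
$$\Lambda^{-1}+2(N+1)(\Lambda-1)^{-1}\sum_{k\geq k_0}k^{-2},$$
which is smaller than $1$ for large $k_0$.
\end{proof}

From now on $k_0$ is fixed.

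\section{Orbits with the same word}

\begin{lemma}\label{close} There is $\lambda<1$ such that any two segments $z_0,\dots,z_n$ and $z_0',\dots,z_n'$ with the same word satisfy
$$|z_k-z_k'|\leq C\lambda^{\min\{k,n-k\}}.$$
If also $n\geq1$, $r_0=r_0'$ and $r_n=r_n'$, then the segments coincide.
\end{lemma}

\begin{proof} Lift the two segments to the same scatterers in $\mathbb R^2$. Let $q_k$, $v_k$ and $\nu_k$ be the position, the outgoing velocity and the outer normal at $z_k$. Put
$$d_k=q_k-q_k',\quad e_k=v_k-v_k',\quad Q_k=\langle d_k,e_k\rangle,\quad E_k=|e_k|^2+c_k|d_k|^2.$$
Since $q_{k+1}-q_k=\tau_kv_k$, we have
$$\langle d_{k+1}-d_k,e_k\rangle=\tfrac12(\tau_k+\tau_k')|e_k|^2.$$
Since $v_k-v_{k-1}=2c_k\nu_k$ and $K\geq K_{\min}$, we have
$$\langle d_k,e_k-e_{k-1}\rangle=2c_k\langle\nu_k,d_k\rangle+2c_k'\langle\nu_k',-d_k\rangle\geq C^{-1}c_k|d_k|^2.$$
So $Q_k$ is nondecreasing, and $Q_{k+1}-Q_{k-1}\geq C^{-1}E_k$ for $0<k<n$. If $d_0=d_n=0$ then all $Q_k$ vanish, so $e_0=0$ and the segments coincide.

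We claim that
\begin{equation}\label{QE}
|Q_k|+|z_k-z_k'|^3\leq CE_k.
\end{equation}
Omit the index $k$. We have $|d|\asymp|\nu-\nu'|$, so $|z-z'|\leq C(|d|+|e|)$. The points lie in one strip, so $|\varphi-\varphi'|\leq Cc$ and therefore $|d|\leq C(|e|+c)$. If $c\leq|e|$ then $|d|\leq C|e|$ and (\ref{QE}) is clear. Otherwise $|d|\leq Cc$, which gives $|d|^3\leq CE$. In this case
$$|\langle d,v^\perp\rangle|\leq c|d|+C|d|^2\leq Cc|d|,\qquad|\langle e,v\rangle|=|e|^2/2,$$
and so $|Q|\leq Cc|d||e|+C|e|^2\leq CE$. This proves (\ref{QE}).

Thus $Q_{k+1}-Q_{k-1}\geq C^{-1}|Q_k|$. Positive values of $Q_k$ grow geometrically towards the future, and negative values grow geometrically in modulus towards the past. As $Q_k$ is bounded, $|Q_k|$ is exponentially small in $\min\{k,n-k\}$. The same is then true of $E_k$, and (\ref{QE}) concludes the proof.
\end{proof}

\section{The density of the invariant measure}

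For $i<j$ let $D_{i,j}$ be the upper right entry of
$$\begin{pmatrix}1&\tau_{j-1}\\0&1\end{pmatrix}\begin{pmatrix}1&0\\\kappa_{j-1}&1\end{pmatrix}\cdots\begin{pmatrix}1&0\\\kappa_{i+1}&1\end{pmatrix}\begin{pmatrix}1&\tau_i\\0&1\end{pmatrix},$$
and define $\rho_{i,j}=c_ic_j/D_{i,j}$. This number does not change when the segment is reversed. By (\ref{jacobi}), $c_j|\partial r_j/\partial\varphi_i|=D_{i,j}$. By Lemma \ref{close}, the pair $(r_i,r_j)$ determines a segment with a given word. So the area formula gives, on the segments with that word and up to the normalization of $\mu$,
\begin{equation}\label{density}
d\mu=\rho_{i,j}\,dr_i\,dr_j.
\end{equation}
We need three properties of $\rho$. \\

\noindent{\it Splitting.} Multiplying the matrices we get, for $i<k<j$,
\begin{equation}\label{split}
\rho_{i,j}=\rho_{i,k}\,\rho_{k,j}/\Theta_k,\qquad\Theta_k=c_k^2(\kappa_k+b_k^-+b_k^+)\asymp c_k.
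\end{equation}
Here
\begin{equation}\label{riccati}
b^-_{i+1}=1/\tau_i,\qquad b^-_{l+1}=\big(\tau_l+(\kappa_l+b_l^-)^{-1}\big)^{-1},
\end{equation}
and $b^+$ is defined in the same way for the reversed segment. Note that $b_l^\pm\asymp1$. The derivative of $\log b^-_{l+1}$ with respect to $\log b_l^-$ lies in $[0,\Lambda^{-1}]$. Its derivatives with respect to $\log\tau_l$ and $\log\kappa_l$ lie in $[-1,1]$. \\

\noindent{\it Expansion.} On an unstable curve $0\leq\xi\leq\eta/K_{\min}$. So $(\xi+\tau_0\eta,\eta)$ is comparable, entry by entry, with $\eta\cdot(\tau_0,1)$. The matrices above are nonnegative, and therefore
\begin{equation}\label{Jrho}
1/J_n\asymp c_n/D_{0,n}=\rho_{0,n}/c_0.
\end{equation}

\noindent{\it Distortion.} On $H_{\pm k}$ the function $\log\cos\varphi$ has oscillation at most $C/k$ and Lipschitz constant at most $Ck^2$. So it is uniformly $1/3$-H\"older on the strips. The polynomial $D_{i,j}$ has nonnegative coefficients and degree at most one in each $\tau_k$ and each $\kappa_k$. For two segments with the same word, $|\tau_k-\tau_k'|\leq|z_k-z_k'|+|z_{k+1}-z_{k+1}'|$. Hence
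\begin{equation}\label{distortion}
|\log\rho_{i,j}-\log\rho_{i,j}'|\leq\sum_{k=i}^j\Big(C|z_k-z_k'|^{1/3}+|\log K_k-\log K_k'|\Big).
\end{equation}
If they have the same $\epsilon$-word, Lemma \ref{close} gives
\begin{equation}\label{weak}
\rho_{i,j}\leq Ce^{\epsilon(j-i)}\rho'_{i,j}.
\end{equation}

\section{Growth of curves}

\begin{lemma}\label{growth} There is $\theta<1$ such that for every $\epsilon>0$ there is $\delta_\epsilon>0$ with the following properties. Call a piece {\bf long} if its length exceeds $\delta_\epsilon$. Let $W\subset M\setminus S_\epsilon$ be an unstable curve with $|W|\leq2\pi$.
\begin{itemize}
\item[A.] A long piece $V$ of generation $n$ satisfies $p(V)\leq C_\epsilon e^{\epsilon n}|T^{-n}V|$.
\item[B.] The pieces of generation $n$ that are not long, and have no long ancestor in generations $1,\dots,n-1$, have total weight at most $C_\epsilon\theta^n$.
\item[C.] The total weight of generation $n$ is at most $C_\epsilon e^{\epsilon n}$.
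\end{itemize}
\end{lemma}

\begin{proof} Item A follows from (\ref{Jrho}) and (\ref{weak}), for any choice of $\delta_\epsilon$.

Let $\theta=\theta_1^{1/2}$ and choose $m$ with $(1+m\#X_\epsilon)\theta_1^m\leq\theta^m$. We may assume that an unstable curve of length $\delta_1$ cannot go around a scatterer. Choose $\delta_\epsilon$ so small that, if $|W|\leq\delta_\epsilon$, then $W$ and its coarse pieces up to generation $m$ have length at most $\delta_1$. For such $W$ and $l\leq m$, the coarse pieces of generation $l$ have total weight at most $\theta_1^l$. Each of them is divided into at most $1+l\#X_\epsilon$ pieces. So generation $m$ has total weight at most $\theta^m$.

An arbitrary $W$ is a union of $C_\epsilon$ short arcs, so each of its first $m$ generations has weight at most $C_\epsilon$. To obtain B, use this bound for the first step, proceed in blocks of $m$ steps, and use it again for the remaining steps.

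For C, group the pieces by the last generation $l\in[1,n]$ in which their ancestor, or the piece itself, is long. By A the long pieces of generation $l$ have total weight at most $C_\epsilon e^{\epsilon l}$. Applying B to each of them, and to $W$ when there is no such $l$, we get the bound $C_\epsilon\sum_{l=0}^ne^{\epsilon l}\theta^{n-l}$.
\end{proof}

\section{Exchanging futures}

Fix $\epsilon$. Let $\Sigma$ be the closed set formed by $S_\epsilon$ and by the points $z$ such that $Tz$ or $T^{-1}z$ is tangential. Then
\begin{equation}\label{nbhd}
\mu\{z\colon\dist(z,\Sigma)\leq\delta\}\leq C_\epsilon\delta.
\end{equation}
Indeed the region $\cos\varphi\leq2\delta^{1/2}$ has measure at most $C\delta$, and outside it the boundary of $H_{\pm k}$ contributes at most $C\delta k^{-2}$. The direction of a tangent drawn from a point of $\Gamma$ to another scatterer is a Lipschitz function of that point. So the rest of $\Sigma$ lies in finitely many Lipschitz curves.

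For a large constant $C_0$ define
$$\Omega_\delta=\{z\colon\dist(z_k,\Sigma)>C_0\delta\Lambda^{-|k|}\text{ for every }k\in\mathbb Z\}.$$
By (\ref{nbhd}) and the invariance of $\mu$,
\begin{equation}\label{Omega}
\mu(\Omega_\delta^c)\leq C_\epsilon\delta.
\end{equation}

\begin{lemma}[Exchange]\label{exchange} Let $m,m'\geq1$, and let $\mathcal P_\delta$ be the set of pairs $z,z'\in\Omega_\delta$ with $|z-z'|\leq\delta$.
\begin{itemize}
\item[A.] For each $(z,z')\in\mathcal P_\delta$ there is a point $y=[z,z']$ as follows. At the times $-m,\dots,0$ its orbit has the $\epsilon$-word of $z$ and stays within $C\delta$ of the orbit of $z$. At the times $0,\dots,m'$ the same holds with $z'$. Moreover $r_{-m}(y)=r_{-m}(z)$ and $r_{m'}(y)=r_{m'}(z')$.
\item[B.] The map $\mathcal X(z,z')=([z,z'],[z',z])=(y,y')$ is injective on $\mathcal P_\delta$. With $\rho=\rho_{-m,m'}$, its Jacobian with respect to $\mu\times\mu$ is
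$$\mathcal R=\frac{\rho(y)\rho(y')}{\rho(z)\rho(z')}\geq C^{-1}e^{-2\epsilon(m+m')}.$$
\end{itemize}
\end{lemma}

\begin{proof} Take the vertical segment through $z_{-m}$ that crosses its strip. Let $V$ be its piece of generation $m$ that contains $z$. Consider the arc of $V$ between $z$ and one of its ends, and let $\ell$ be its length. The preimage of this arc at time $-k$ has length at most $\ell\Lambda^{-k}$. If the closures of these arcs, $0\leq k\leq m$, were all disjoint from $\Sigma$, the piece could be prolonged. So $\dist(z_{-k},\Sigma)\leq C\ell\Lambda^{-k}$ for some $k$, and $\ell\geq C_0\delta/C$.

Reversing time we get a similar curve $V'$ through $z'$, on which $r_{m'}$ is constant. By (\ref{slope}) the slopes of $V$ and $V'$ have opposite signs and are bounded away from $0$ and $\infty$. If $C_0$ is large they cross at a point $y$ within $C\delta$ of $z$. This proves A.

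Describe an orbit by its left data, namely $r_{-m}$ and the word between the times $-m$ and $0$, and by its right data, namely $r_{m'}$ and the word between the times $0$ and $m'$. By (\ref{density}), $\mu$ has density $\rho$ with respect to the product of counting and Lebesgue measures. We set $\rho=0$ on data that do not occur. In these coordinates $\mathcal X$ swaps the right data of the two orbits. This is an involution that preserves the product measure, which gives injectivity and the formula for $\mathcal R$. The four points lie in one strip at time $0$. So the lower bound follows from (\ref{split}) with $k=0$ and from (\ref{weak}).
\end{proof}

\heading{V. THE THREE PROPERTIES.}

\section{Loss of memory}

\begin{proof}[Proof of Theorem \ref{memory}] Let
$$\Delta_n=\sum_{a,w,b}\Big|\mu(awb)-\frac{\mu(aw)\mu(wb)}{\mu(w)}\Big|,$$
where $a,b$ are letters and $w$ runs over the words of length $n$ with positive probability. We first show that $\Delta_n$ decays exponentially. \\

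\noindent{\bf Step I. A coupling.} Write $n+2=m+m'$ with $|m-m'|\leq1$, and let $awb$ be the word of $z_{-m},\dots,z_{m'}$. Choose $z$ with law $\mu$, and then $z'$ independently with law $\mu$ conditioned on having the same $w$. Denote by $\mathbb P$ the law of $(z,z')$ and by $a'wb'$ the word of $z'$. Both marginals of $\mathbb P$ are $\mu$, and $\Delta_n$ is the $\ell^1$ distance between the laws of $(a,w,b)$ and $(a,w,b')$.

By Lemma \ref{close} we have $|z-z'|\leq\delta:=C\lambda^{n/2}$. The exchange $\mathcal X$ keeps $w$, so its Jacobian with respect to $\mathbb P$ is also $\mathcal R$. The point $y=[z,z']$ has word $awb'$. Suppose we find $\mathcal E\subset\mathcal P_\delta$ such that
\begin{equation}\label{goal}
\mathbb P(\mathcal E)\geq1-t\quad\text{and}\quad\mathcal R\geq1-t\text{ on }\mathcal E.
\end{equation}
Then both laws dominate $(1-t)$ times the image of $\mathbb P|_{\mathcal E}$ under $(a,w,b')$. So $\Delta_n\leq4t$. \\

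\noindent{\bf Step II. Regular points.} Let $h=\lambda^{n/8}$, and let $\bar K(r)$ be the average of $K$ on $[r,r+h]$. Call a point of $M$ {\bf regular} if $|K(r)-\bar K(r)|\leq h^{s/2}$. By $A_3$ we have $\int|K-\bar K|\,dr\leq Ch^s$, so the other points have measure at most $Ch^{s/2}$. The function $\bar K$ has Lipschitz constant $C/h$. Hence two regular points at distance at most $Ch^2$ satisfy
\begin{equation}\label{regular}
|z-z'|^{1/3}+|\log K-\log K'|\leq Ch^{s/2}.
\end{equation}

Let $\mathcal E$ be the set of pairs in $\mathcal P_\delta$ for which the four orbits $z,z',y,y'$ are regular at all times in $[-m,m']$. The probability that this fails for $z$ or $z'$ is at most $Cnh^{s/2}$. For $y$ and $y'$ we change variables by $\mathcal X$, which costs a factor $Ce^{2\epsilon n}$ by Lemma \ref{exchange}.B. Together with (\ref{Omega}) this gives
$$\mathbb P(\mathcal E^c)\leq C_\epsilon\lambda^{n/2}+Cne^{2\epsilon n}\lambda^{sn/16}.$$
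Fix $\epsilon$ such that $e^{2\epsilon}\lambda^{s/16}<1$. \\

\noindent{\bf Step III. The Jacobian on $\mathcal E$.} Split the four densities at time $0$, as in (\ref{split}). By Lemma \ref{exchange}.A, (\ref{distortion}) and (\ref{regular}), each of
$$\frac{\rho_{-m,0}(y)}{\rho_{-m,0}(z)},\quad\frac{\rho_{-m,0}(y')}{\rho_{-m,0}(z')},\quad\frac{\rho_{0,m'}(y)}{\rho_{0,m'}(z')},\quad\frac{\rho_{0,m'}(y')}{\rho_{0,m'}(z)}$$
has logarithm at most $Cnh^{s/2}$ in modulus. It remains to compare the factors $\Theta_0$. The four orbits share $w$. By Lemma \ref{close} they are within $Ch^2$ of each other for $|k|\leq n/4$, so (\ref{regular}) applies at those times. The recursion (\ref{riccati}) contracts in logarithmic scale. Therefore the four values of $\log\Theta_0$ differ by at most $C(h^{s/2}+\Lambda^{-n/4})$. Thus (\ref{goal}) holds with $t$ exponentially small, and $\Delta_n\leq C\theta^n$. \\

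\noindent{\bf Step IV. Conclusion.} The number $\Delta_n$ is the mean $\ell^1$ distance between the conditional laws of a letter given the next $n$ letters and given the next $n+1$. By Bayes' formula, $\int\|P_x^{i+1}-P_x^i\|\,d\mu$ is the mean distance between the conditional laws of $\omega_{-i-1}$ given $\F[-i,0)$ and given $\F[-i,\infty)$. So it is at most $\sum_{j\geq i}\Delta_j$. Summing over $i\geq n$ and using martingale convergence we obtain (\ref{M}). The definition of $\Delta_n$ is symmetric in time, so the same holds for the reversed process.
\end{proof}

\section{The upper bound}

\begin{proof}[Proof of Theorem \ref{upper}] We have $D_{0,n}\geq\tau_0\prod_{0<k<n}\kappa_k\tau_k$. By (\ref{density}) it follows that $\mu(w)\leq C^n\prod_{k=0}^n\sup c_k$, where each supremum is over the strip prescribed by $w$. Since $\sum k^{-3/2}<\infty$, we get (\ref{S}).

Fix $\epsilon$ and $n$. For almost every $z$, consider the vertical segment through $z_{-n}$ that crosses its strip. Let $V_i(z)$ be its piece of generation $n+i$ that contains $z_i$. Reversing time and starting from $z_{3n}$, define in the same way pieces $V_j'(z)$ containing $z_j$. Let $G$ be the set of $z$ such that $V_i(z)$ is long for some $i\in[0,n/2]$ and $V_j'(z)$ is long for some $j\in[n/2,n]$.

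By Lemma \ref{growth}.B and C, the points of a vertical segment for which there is no such $i$ have total length at most $C_\epsilon e^{\epsilon n}\theta^{n/2}$. Multiply by $\sup\cos\varphi$, add over the strips and integrate in $r$. Arguing likewise for $j$ we get
\begin{equation}\label{G}
\mu(G^c)\leq C_\epsilon e^{2\epsilon n}\theta^{n/2}.
\end{equation}

Now fix $i$ and $j$, and fix the endpoints $r_{-n}=r$ and $r_{3n}=r'$. We bound the sum of $\rho_{-n,3n}$ over the orbits in $A\cap B$ with these endpoints for which $V_i$ and $V_j'$ are long. By Lemma \ref{close} such an orbit is determined by the pair $(V_j,V_j')$. Long pieces fit in only finitely many strips, so $c_j\geq C_\epsilon^{-1}$ and (\ref{split}) gives
$$\rho_{-n,3n}\leq C_\epsilon\,\rho_{-n,j}\,\rho_{j,3n}.$$
Membership in $A$ depends only on $V_i$. Use (\ref{Jrho}), then Lemma \ref{growth}.C for the descendants $V_j$ of each $V_i$, and then Lemma \ref{growth}.A for $V_i$. We obtain
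$$\sum_{V_j}\sup\rho_{-n,j}\leq C_\epsilon e^{\epsilon(n+j)}\int1_{T^{-n}A}(r,\varphi)\cos\varphi\,d\varphi.$$
Membership in $B$ depends only on $V_j'$, and Lemma \ref{growth}.A gives
$$\sum_{V_j'}\sup\rho_{j,3n}\leq C_\epsilon e^{\epsilon(3n-j)}\int1_{T^{3n}B}(r',\varphi)\cos\varphi\,d\varphi.$$
Multiply these bounds, integrate in $r$ and $r'$, and add over $i$ and $j$. By (\ref{density}),
\begin{equation}\label{AGB}
\mu(A\cap G\cap B)\leq C_\epsilon n^2e^{4\epsilon n}\mu(A)\mu(B).
\end{equation}
Finally let $\epsilon=\epsilon_n$ tend to zero so slowly that $\log C_{\epsilon_n}=o(n)$. Then (\ref{G}) and (\ref{AGB}) give (\ref{U}).
\end{proof}

\section{Eigenfunctions have bounded variation}

We use the following fact \cite[Theorem 3.77]{afp}. Let $u$ have locally bounded variation in a planar domain, and let $W$ be a Lipschitz graph in it. Then $u$ has one-sided approximate limits at almost every point of $W$. The restriction of $|Du|$ to $W$ is arc length multiplied by the modulus of the difference of these limits.

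\begin{proof}[Proof of Theorem \ref{eigen}] \ \\

\noindent{\bf Step I. Approximation by words.} By Lemma \ref{close} the letters generate, so $u$ is an $L^1$ limit of $\F[-k,k)$-measurable functions. Compose them with $T^{\pm k}$ and use the equation of $u$. This shows that $u$ is measurable with respect to the past, and also with respect to the future. Let $u_n^-$ and $u_n^+$ be its conditional expectations on $\F[-n,0)$ and $\F[0,n)$. Then $u=\int u\,dP_x$ and $u_n^-=\int u\,dP_x^n$. By Theorem \ref{memory} and its reversed form,
$$|u-u_n^\pm|_{L^1(\mu)}\leq C\theta^n|u|_\infty.$$
Fix $\epsilon$ such that $e^{4\epsilon}\theta<1$. From here on constants may depend on $\epsilon$ and $u$. \\

\noindent{\bf Step II. Hopf's argument.} Apply Lemma \ref{exchange} with $m=m'=n$. For $y=[z,z']$ we have $u_n^-(z)=u_n^-(y)$ and $u_n^+(z')=u_n^+(y)$. Changing variables by $\mathcal X$,
$$\iint_{\mathcal P_\delta}|u_n^-(z)-u_n^+(z')|\,d\mu\,d\mu\leq Ce^{4\epsilon n}\int|u_n^--u_n^+|\,d\mu\longrightarrow0.$$
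So for each $\delta$ we have $u(z)=u(z')$ for almost every $(z,z')\in\mathcal P_\delta$. \\

\noindent{\bf Step III. The derivative of $u$.} Let $f$ be a $C^1$ function with compact support in the interior of $M$, with $|f|\leq\cos\varphi$. Given a small $v\in\mathbb R^2$, let $\delta$ be the power of $2$ in $[|v|,2|v|)$. For almost every $v$ and $z$, Step II shows that $u(z+v)=u(z)$ unless $z$ or $z+v$ lies outside $\Omega_\delta$. By (\ref{Omega}),
\begin{equation}\label{quotient}
\int|u(z+v)-u(z)|\,|f(z)|\,dr\,d\varphi\leq C|v|,
\end{equation}
with $C$ independent of $f$. By continuity this holds for all small $v$. Hence $u$ has locally bounded variation in the interior of $M$, and
\begin{equation}\label{BV}
\int\cos\varphi\,d|Du|<\infty.
\end{equation}

Let $\Sigma_N$ be the closed set of points $z$ such that $z_k\in\Sigma$ for some $|k|\leq N$. Suppose that the support of $f$ avoids $\Sigma_N$. For small $\delta$, the conditions with $|k|\leq N$ in the definition of $\Omega_\delta$ hold on a neighbourhood of this support. By (\ref{nbhd}) we can then replace $C$ by $C\Lambda^{-N}$ in (\ref{quotient}). So the integral in (\ref{BV}), taken over the complement of $\Sigma_N$, is at most $C\Lambda^{-N}$. Consequently $|Du|$ is carried by $\bigcup_N\Sigma_N$.

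This is the set of points whose orbit meets $S_\epsilon$. The set $S_\epsilon$ consists of horizontal and vertical segments. So $\bigcup_N\Sigma_N$ is covered by countably many unstable curves and time reversals of unstable curves. \\

\noindent{\bf Step IV. There are no jumps.} Let $W$ be an unstable curve in the interior of $M$ and suppose that $|Du|(W)>0$. Then the jump of $u$ has modulus at least some $t>0$ on a set $W'\subset W$ of positive length. By Lemma \ref{onestep}, all but countably many points of $W$ have no tangential collision in the future. Near such a point $T^n$ is bi-Lipschitz, and $u\circ T^n$ equals $u$ times a constant of modulus one. Bi-Lipschitz maps preserve one-sided approximate limits. So $u$ jumps by at least $t$ almost everywhere on $T^nW'$. Since $T^n$ is injective, (\ref{jacobi}) and (\ref{expansion}) give
$$\int\cos\varphi\,d|Du|\geq t\int_{W'}\xi_n\geq t\,\tau_{\min}\Lambda^{n-1}|W'|.$$
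For large $n$ this contradicts (\ref{BV}). The same argument with $T^{-1}$ applies to time reversals of unstable curves. Hence $Du=0$, which is the first assertion. \\

\noindent{\bf Step V. Weak mixing.} Join two scatterers in $\mathbb R^2$ by an edge if there is a flight between them with no tangential end. Such flights form an open set. The resulting graph is connected: a generic segment between two scatterers crosses a chain of scatterers, and consecutive ones are joined.

The graph also contains a triangle. Take a generic line tangent to a scatterer $O_2$. It meets the nearest scatterers $O_1$ and $O_3$ on either side transversally. Moving it slightly away from $O_2$ gives a flight from $O_1$ to $O_3$. Moving it slightly into $O_2$ gives flights from $O_1$ to $O_2$ and from $O_2$ to $O_3$.

Now let $\zeta$ be a constant and let $u\neq0$ be a bounded eigenfunction. Its values on the scatterers satisfy $u(O')=\zeta u(O)$ along every edge. By connectedness none of them is zero. The triangle gives $\zeta^2=\zeta$. So $\zeta=1$ and $u$ is constant. An arbitrary eigenfunction can be truncated along the invariant function $|u|$, so $T$ is weakly mixing.
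\end{proof}

\heading{VI. THE RENEWAL EQUATION.}

\section{Proof of Theorem \ref{criterion}}

In this section $T$ denotes the shift and $\mu$ the law of the process. We work with the transfer operator on functions of the past,
$$L\phi(x)=\sum_aP_x(a)\,\phi(xa).$$
It is positive, fixes the constants and preserves integrals. Denote by $\mathbb E(\phi\,|\,w)$ the mean of $\phi$ over the pasts that end with the word $w$. Let $\Pi_n$ be the linear map on measures that keeps the law of the first $n$ letters of the future, and continues each word with its conditional law under $\mu$. It does not increase total variation. Put
$$g_n(x)=\|P_x-\Pi_nP_x\|=\sum_{|w|=n}P_x(w)\,\|P_{xw}-P_{xw}^n\|.$$
Choose $\gamma\in(0,1]$ such that (\ref{M}) and (\ref{U}) hold with $\theta=e^{-2\gamma}$. By stationarity $\int g_n\,d\mu\leq Ce^{-2\gamma n}$.

\subsection*{Step 1: The depth of a past}

Call a word $w$ of length $m$ {\bf light} if $\mu(w)<e^{-C_1m}$. By (\ref{S}) we can fix $C_1\geq1$ such that the light words of length $m$ have total probability at most $e^{-\gamma m}$. Let $B_m\in\F[-m,0)$ be the set of pasts whose last $m$ letters form a word $w$ such that
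$$w\text{ is light,}\quad\text{or}\quad\|P_x^m-P_x^{m-1}\|>e^{-\gamma m},\quad\text{or}\quad\mu(G_m^c\,|\,w)>e^{-\gamma m}.$$
Markov's inequality gives $\mu(B_m)\leq Ce^{-\gamma m}$. The {\bf depth} $R(x)$ is the largest $m$ with $x\in B_m$, and $0$ if there is none. So $\mu(R\geq m)\leq Ce^{-\gamma m}$.

Let $m>R(x)$. Then $\|P_x-P_x^m\|\leq Ce^{-\gamma m}$. By (\ref{U}),
\begin{equation}\label{far}
P_x(F)\leq\psi_m\,\mu(F)+Ce^{-\gamma m}\quad\text{for }F\in\F[m,3m).
\end{equation}
Moreover $P_x^m$ is an average of the measures $P_y$ against a density bounded by $e^{C_1m}$. Let $g$ be either $g_n$ or the function $x\mapsto P_x(F)$, for an arbitrary future event $F$. In both cases $g(x)$ is a convex $2$-Lipschitz function of $P_x$. Therefore
\begin{equation}\label{near}
g(x)\leq e^{C_1m}\int g\,d\mu+Ce^{-\gamma m}.
\end{equation}

Define
$$\varrho=\frac{\gamma}{8C_1},\qquad\sigma=\frac{\gamma\varrho}{12},\qquad\V=e^{\sigma R}.$$
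Note that $\varrho\leq1/8$ and that $\V^2$ is integrable. Let $\mathcal B\subset L^1(\mu)$ be the Banach space of functions of the past with finite norm $|\phi|_{\mathcal B}=\operatorname{ess\,sup}|\phi|/\V$.

\subsection*{Step 2: Accepted words}

A word $w$ of length $n\geq1$ is {\bf accepted} if it is not light and
$$\mathbb E(\V^2+L\V^2\,|\,w)\leq4e^{\sigma\varrho n}.$$
There are finitely many accepted words of each length. Let $f_n(x)$ be the $P_x$-probability that the first $n$ letters of the future form a word that is not accepted. \\

\noindent{\bf Claim.} {\it If $R(x)\leq\varrho(n+1)$ then $f_n(x)+g_n(x)\leq Ce^{-\gamma\varrho n/4}$.} \\

We may assume that $n$ is large. Apply (\ref{near}) with $m=\lfloor\varrho(n+1)\rfloor+1$. Since $e^{C_1m}\leq Ce^{\gamma n/8}$, we get
\begin{equation}\label{near2}
g(x)\leq Ce^{-\gamma\varrho n}\quad\text{whenever}\quad\int g\,d\mu\leq Ce^{-\gamma n/4}.
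\end{equation}
This takes care of $g_n$. Now put
$$l=\lfloor n/2\rfloor,\qquad U=\bigcup_{\varrho n/2<k\leq l}B_k,\qquad Y=\V^2\,1_{\{R>l\}}.$$
Then $U\in\F[-l,0)$, and
$$\mu(U)\leq Ce^{-\gamma\varrho n/2},\qquad\int Y\,d\mu\leq Ce^{-\gamma n/4},\qquad\V^2\leq e^{\sigma\varrho n}+e^{\sigma n}1_U+Y.$$
So a word $w$ of length $n$ that is not accepted satisfies one of the following.
\begin{itemize}
\item[i.] It is light, or $\mathbb E(Y+LY\,|\,w)>1$.
\item[ii.] $\mathbb E(1_U+L1_U\,|\,w)>e^{-\sigma n}$.
\end{itemize}
The words in i have $\mu$-probability at most $Ce^{-\gamma n/4}$, so (\ref{near2}) applies to them. By Markov's inequality, the words in ii have $P_x$-probability at most
$$e^{\sigma n}\big(P_x(T^{-n}U)+\Pi_nP_x(T^{-n-1}U)\big)\leq e^{\sigma n}\big(P_x(T^{-n}U)+P_x(T^{-n-1}U)+g_n(x)\big).$$
Both events belong to $\F[l,3l)$, and $l>R(x)$. By (\ref{far}) and $\psi_l=e^{o(n)}$, the last expression is at most $Ce^{\sigma n}e^{-\gamma\varrho n/3}=Ce^{-\gamma\varrho n/4}$. This proves the Claim.

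\subsection*{Step 3: Operators of finite rank}

Let $\chi(w)$ be $1$ if $w$ is accepted and $0$ otherwise. Define $A_0=0$ and
$$A_n\phi(x)=\sum_{|w|=n}P_x(w)\,\chi(w)\,\mathbb E(\phi\,|\,w),\qquad N_n=A_n-A_{n-1}L.$$
The operators $A_n$ have finite rank and map $L^1$ continuously into $L^\infty$. So $N_n$ is a bounded operator of finite rank on $\mathcal B$.

We show that its norm decays exponentially. Let $n\geq2$, and write a word of length $n$ as $w=va$, where $a$ is a letter. By stationarity
$$\mathbb E(L\phi\,|\,v)=\sum_a\frac{\mu(va)}{\mu(v)}\,\mathbb E(\phi\,|\,va).$$
Hence $N_n\phi(x)=\sum_w(\pi(w)-\pi'(w))\,\mathbb E(\phi\,|\,w)$, where
$$\pi(w)=P_x(w)\chi(w),\qquad\pi'(w)=P_x(v)\chi(v)\frac{\mu(va)}{\mu(v)}.$$
We have
$$\sum_w|\pi(w)-\pi'(w)|\leq\min\{2,\ f_n(x)+f_{n-1}(x)+g_{n-1}(x)\}.$$
By the definition of accepted words,
$$\sum_w(\pi(w)+\pi'(w))\,\mathbb E(\V^2\,|\,w)\leq8e^{\sigma\varrho n}.$$
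If $|\phi|\leq\V$, the Cauchy--Schwarz inequality gives
$$|N_n\phi(x)|^2\leq8e^{\sigma\varrho n}\min\{2,\ f_n(x)+f_{n-1}(x)+g_{n-1}(x)\}.$$
If $R(x)>\varrho n$, the right side is at most $16e^{-\sigma\varrho n}\V(x)^2$. If $R(x)\leq\varrho n$, the Claim bounds it by $Ce^{\sigma\varrho n-\gamma\varrho n/4}\leq Ce^{-\sigma\varrho n}$. Therefore
\begin{equation}\label{Nn}
|N_n|_{\mathcal B}\leq Ce^{-\sigma\varrho n/2}.
\end{equation}

\subsection*{Step 4: Solving the equation}

Let $F\in\F[0,\infty)$ and put
$$\phi_t(x)=P_x(T^{-t}F)-\mu(F).$$
Then $\phi_t=L^t\phi_0$ and $|\phi_t|\leq1$. Since $N_n\phi_{t-n}=A_n\phi_{t-n}-A_{n-1}\phi_{t-n+1}$, the sum below telescopes, and
\begin{equation}\label{renewal}
\phi_t=\sum_{n=1}^tN_n\phi_{t-n}+h_t,\qquad h_t=\phi_t-A_t\phi_0.
\end{equation}
Without the factor $\chi$, the sum defining $A_t\phi_0(x)$ would equal $\Pi_tP_x(T^{-t}F)-\mu(F)$. So $|h_t|\leq\min\{2,f_t+g_t\}$ for $t\geq1$. Considering again the cases $R>\varrho t$ and $R\leq\varrho t$, we get
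\begin{equation}\label{ht}
|h_t|_{\mathcal B}\leq Ce^{-\sigma\varrho t},
\end{equation}
with $C$ independent of $F$.

Let $\Phi(z)$, $N(z)$ and $H(z)$ be the power series with coefficients $\phi_t$, $N_t$ and $h_t$. By (\ref{renewal}),
$$(I-N(z))\,\Phi(z)=H(z)\quad\text{for }|z|<1.$$
By (\ref{Nn}) and (\ref{ht}), $N$ and $H$ are holomorphic on the disc $|z|<e^{\sigma\varrho/2}$. Moreover $N(z)$ is compact and $N(0)=0$. The analytic Fredholm theorem \cite{steinberg} says that, for a holomorphic family of compact operators on a connected domain, $(I-N(z))^{-1}$ is meromorphic as soon as it exists at one point. So $\Phi$ extends meromorphically to that disc.

Let $|z_0|=1$. Since $|\Phi(z)|_{\mathcal B}\leq(1-|z|)^{-1}$ for $|z|<1$, a pole of $\Phi$ at $z_0$ must be simple. For every bounded function $f$ of the past, weak mixing shows that
$$\Big|\int f\phi_t\,d\mu\Big|=\Big|\int f\cdot(1_F-\mu(F))\circ T^t\,d\mu\Big|$$
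tends to zero in the sense of Ces\`aro. Hence $(1-b)\int f\,\Phi(bz_0)\,d\mu\to0$ as $b\uparrow1$, and the residue at $z_0$ vanishes. So $\Phi$ has no pole on the unit circle.

Choose $b\in(1,e^{\sigma\varrho/2})$ such that $(I-N(z))^{-1}$ has no pole with $1<|z|\leq b$. This number does not depend on $F$. The function $\Phi$ is holomorphic on $|z|\leq b$, and it is bounded on $|z|=b$ uniformly in $F$. By Cauchy's formula
$$|P_x(T^{-t}F)-\mu(F)|\leq Cb^{-t}\V(x)$$
for almost every $x$. Take the supremum over $F$ in a countable generating algebra and integrate. We obtain $\beta(t)\leq Cb^{-t}$. \qed

\section{Back to billiards}

\begin{proof}[Proof of Theorem \ref{main}] The letters generate by Lemma \ref{close}. Theorems \ref{memory}, \ref{upper} and \ref{eigen} provide the hypotheses of Theorem \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{decay}] Merge all but finitely many letters into one. By Theorem \ref{main} the resulting process is weak Bernoulli. Such processes are Bernoulli, and so is a system generated by an increasing sequence of Bernoulli factors \cite{ornstein}. Hence $T$ is Bernoulli.

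By Lemma \ref{close}, a function $f\in C^\alpha(M)$ differs by at most $C\lambda^{\alpha k}|f|_{C^\alpha}$ from its conditional expectation on $\F[-k,k)$. Replace $f$ and $g$ by these approximations, with $k=\lfloor n/4\rfloor$. Their correlation at time $n$ is at most $C\beta(n-2k)|f|_\infty|g|_\infty$, which gives the exponential decay.

Ibragimov \cite{ibragimov} proved the Central Limit Theorem for a bounded function of a stationary process, provided that the strong mixing coefficients and the $L^1$ errors of the above approximations are both summable. The strong mixing coefficients are at most $\beta(n)$, so it applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{diffusion}] Choose representatives $O_i$ of the scatterers modulo $\mathbb Z^2$. If the flight of $z$ goes from $O_i+k$ to $O_j+k'$, let $\Xi(z)=k'-k$. This is a bounded function of $\omega_0$, and it has mean zero by time reversal.

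Let $e\in\mathbb R^2\setminus\{0\}$ and suppose that $\langle e,\Xi\rangle$ has zero asymptotic variance. Its correlations decay exponentially, so its Birkhoff sums are bounded in $L^2$. Therefore $\langle e,\Xi\rangle=g\circ T-g$ for some real $g\in L^2$. Theorem \ref{eigen}, applied to $e^{ig}$ and $e^{i\sqrt2g}$, shows that $g$ is constant on each component of $M$. For every $k\in\mathbb Z^2$ there is a chain of flights from $O_1$ to $O_1+k$, by Step V in the proof of that theorem. Adding the equation along the chain we get $\langle e,k\rangle=0$. This is absurd, so the asymptotic covariance of $\Xi$ is positive definite.

A bounded, centered, stationary sequence with summable strong mixing coefficients and positive asymptotic variance satisfies the functional Central Limit Theorem \cite{oy}. This applies to each $\langle e,\Xi\rangle$, and increments over disjoint time intervals are asymptotically independent by Theorem \ref{main}. So the rescaled Birkhoff sums of $\Xi$ converge to a nondegenerate planar Brownian motion.

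Finally, let $n(t)$ be the number of collisions up to time $t$. Then $q(t)$ stays at bounded distance from $\sum_{k<n(t)}\Xi\circ T^k$. By ergodicity $n(t)/t\to(\int\tau_0\,d\mu)^{-1}$ almost surely. This change of time multiplies the covariance by a positive constant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{afp} L. Ambrosio, N. Fusco and D. Pallara. {\it Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

\bibitem{bou} H. Boukhecham. Existence of SRB measures for hyperbolic maps with weak regularity. arXiv:2205.15590.

\bibitem{bowen} R. Bowen. A horseshoe with positive measure. {\it Invent. Math.} 29 (1975).

\bibitem{bn} M. Brown and P. N\'andori. Statistical properties of type D dispersing billiards. arXiv:2006.05231.

\bibitem{bs} L. A. Bunimovich and Ya. G. Sinai. Statistical properties of Lorentz gas with periodic configuration of scatterers. {\it Comm. Math. Phys.} 78 (1981).

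\bibitem{bsc} L. A. Bunimovich, Ya. G. Sinai and N. I. Chernov. Statistical properties of two-dimensional hyperbolic billiards. {\it Russian Math. Surveys} 46 (1991).

\bibitem{chernov} N. Chernov. Decay of correlations and dispersing billiards. {\it J. Stat. Phys.} 94 (1999).

\bibitem{cm} N. Chernov and R. Markarian. {\it Chaotic billiards}. American Mathematical Society, 2006.

\bibitem{dst} J. De Simoi and I. P. T\'oth. An expansion estimate for dispersing planar billiards with corner points. {\it Ann. Henri Poincar\'e} 15 (2014).

\bibitem{dl} M. F. Demers and C. Liverani. Recent progress in the application of transfer operators to dispersing billiards. arXiv:2606.10155.

\bibitem{dz} M. F. Demers and H.-K. Zhang. Spectral analysis of the transfer operator for the Lorentz gas. {\it J. Mod. Dyn.} 5 (2011).

\bibitem{go} G. Gallavotti and D. S. Ornstein. Billiards and Bernoulli schemes. {\it Comm. Math. Phys.} 38 (1974).

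\bibitem{hk} F. Hofbauer and G. Keller. Ergodic properties of invariant measures for piecewise monotonic transformations. {\it Math. Z.} 180 (1982).

\bibitem{ibragimov} I. A. Ibragimov. Some limit theorems for stationary processes. {\it Theory Probab. Appl.} 7 (1962).

\bibitem{keller} G. Keller. Generalized bounded variation and applications to piecewise monotonic transformations. {\it Z. Wahrsch. Verw. Gebiete} 69 (1985).

\bibitem{ly} A. Lasota and J. A. Yorke. On the existence of invariant measures for piecewise monotonic transformations. {\it Trans. Amer. Math. Soc.} 186 (1973).

\bibitem{lw} C. Liverani and M. P. Wojtkowski. Ergodicity in Hamiltonian systems. {\it Dynamics Reported} 4 (1995).

\bibitem{oy} H. Oodaira and K. Yoshihara. Functional central limit theorems for strictly stationary processes satisfying the strong mixing condition. {\it K\=odai Math. Sem. Rep.} 24 (1972).

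\bibitem{ornstein} D. S. Ornstein. {\it Ergodic theory, randomness, and dynamical systems}. Yale University Press, 1974.

\bibitem{pp} W. Parry and M. Pollicott. Zeta functions and the periodic orbit structure of hyperbolic dynamics. {\it Ast\'erisque} 187--188 (1990).

\bibitem{quas} A. N. Quas. Non-ergodicity for $C^1$ expanding maps and $g$-measures. {\it Ergodic Theory Dynam. Systems} 16 (1996).

\bibitem{ry} C. Robinson and L.-S. Young. Nonabsolutely continuous foliations for an Anosov diffeomorphism. {\it Invent. Math.} 61 (1980).

\bibitem{sarig} O. Sarig. Subexponential decay of correlations. {\it Invent. Math.} 150 (2002).

\bibitem{sinai} Ya. G. Sinai. Dynamical systems with elastic reflections. {\it Russian Math. Surveys} 25 (1970).

\bibitem{sc} Ya. G. Sinai and N. I. Chernov. Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls. {\it Russian Math. Surveys} 42 (1987).

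\bibitem{steinberg} S. Steinberg. Meromorphic families of compact operators. {\it Arch. Rational Mech. Anal.} 31 (1968).

\bibitem{young} L.-S. Young. Statistical properties of dynamical systems with some hyperbolicity. {\it Ann. of Math.} 147 (1998).

\end{thebibliography}

\end{document}
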